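\documentclass[reqno,11pt]{amsart}

\numberwithin{equation}{section}

\usepackage{amssymb,amsmath,amsthm}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\|#1\|}

\newtheorem{teo}{Theorem}[section]
\newtheorem{lem}[teo]{Lemma}
\newtheorem{cor}[teo]{Corollary}
\theoremstyle{definition}
\newtheorem{ej}[teo]{Example}
\newtheorem{obs}[teo]{Remark}

\begin{document}

\title{A volume theorem for hyperbolic extensions of free groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be a free group of finite rank and let $\Gamma$ be a convex cocompact, purely atoroidal subgroup of $\Out(F)$. For $\phi\in\Gamma$ let $V(\phi)$ be minus the $L^{2}$--torsion of $F\rtimes_{\phi}\Z$, the invariant that plays the role of hyperbolic volume for this group. We prove an analogue of Brock's volume theorem for $\Gamma$. Up to multiplicative constants that depend only on $\Gamma$, the number $V(\phi)$ equals the translation length of $\phi$ on the free factor complex, and also the logarithm of its stretch factor. The proof expresses $V(\phi)$ through the Lyapunov exponents of a product of Fox Jacobians in the von Neumann algebra of $F$, and shows that a fixed proportion of the singular values of such a product grows exponentially. As a consequence we determine, up to a constant factor, the size of the smallest aspherical $2$--complex for each of these groups.
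\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be the free group of rank $r\geq 3$. Every $\phi\in\Out(F)$ determines a free--by--cyclic group $G_{\phi}=F\rtimes_{\phi}\Z$. We attach three numbers to $\phi$. The first is the stretch factor $\lambda(\phi)$, the largest exponential growth rate of a conjugacy class under iteration. The second is the stable translation length $\ell(\phi)$ on the free factor complex $\cF$. The third is
$$
V(\phi):=-\rho^{(2)}(G_{\phi}),
$$
where $\rho^{(2)}$ is the $L^{2}$--torsion \cite{Lu}. If $\phi$ is induced by a pseudo--Anosov map of a punctured surface, then $6\pi V(\phi)$ is the hyperbolic volume of the mapping torus \cite{LS}. For this reason $V(\phi)$ is regarded as the volume of $G_{\phi}$ in general. A finitely generated subgroup $\Gamma\leq\Out(F)$ is \emph{convex cocompact} if its orbit map into $\cF$ is a quasi--isometric embedding. It is \emph{purely atoroidal} if none of its elements of infinite order fixes a nontrivial conjugacy class of $F$. These are the subgroups from which Dowdall and Taylor \cite{DT} obtain hyperbolic extensions of $F$, and a random finitely generated subgroup is of this kind \cite{TT}.

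This paper is about the problem of bounding $V(\phi)$ from below by the complexity of $\phi$. We solve it for the subgroups just described: for each such $\Gamma$ there is a constant $C$ with
\begin{equation}\label{eqmain}
C^{-1}\ell(\phi)\leq V(\phi)\leq C\,\ell(\phi)
\quad\text{and}\quad
C^{-1}\log\lambda(\phi)\leq V(\phi)\leq C\log\lambda(\phi)
\end{equation}
for all $\phi\in\Gamma$. The substance of \eqref{eqmain} is that the lower bounds hold with a single constant for the whole of $\Gamma$.

Upper bounds for $V(\phi)$ in terms of train track data are due to Matt Clay \cite{C1}. He conjectured that $V(\phi)>0$ whenever $\lambda(\phi)>1$, and in \cite{C2} he derived positivity from a hypothesis called the chain flare condition. Robinson Arrieta \cite{RA} showed that this hypothesis fails on the rose for atoroidal irreducible automorphisms. We know of no earlier lower bound proportional to translation length, apart from those inherited from $3$--manifolds.

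For surfaces the picture is classical. Jeffrey Brock \cite{Br} proved that the volume of a pseudo--Anosov mapping torus is comparable to the Weil--Petersson translation length. The volume is always at most a multiple of $\log\lambda$, and the two are comparable under a bounded geometry assumption (see \cite{KKT} and \cite{KM}). The lower bounds rest on the hyperbolic metric of the mapping torus. No such metric is available here, since $G_{\phi}$ is not a $3$--manifold group when $\phi$ is atoroidal. Our theorem corresponds to the bounded geometry case of Brock's theorem. We do not obtain an estimate on all of $\Out(F)$ with constants depending only on $r$.

In place of a metric we use Lyapunov exponents in a finite von Neumann algebra. Kargin \cite{Ka} introduced them for free operators, and Tucci \cite{Tu} computed their distribution by comparing the product with a power of one operator and applying the limit theorem of Haagerup and Schultz \cite{HS}. Deninger \cite{De} related such exponents to determinants, and a general theory is developed in \cite{BHL}. The same passage between products and powers gives
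$$
V(\phi)=\lim_{l\to\infty}\frac{1}{l}\,\Tr\log^{+}|J(h^{l})|,
$$
where $h$ is a graph map representing $\phi$ and $J(h^{l})$ is the Fox Jacobian of its $l$--th iterate.

We cut this Jacobian into $N$ factors of bounded size along a fold line. The factors are neither free nor identically distributed, and a priori all the large singular values of the product could lie in a spectral subspace whose dimension tends to zero with $N$. To exclude this we commute the resolvents of the product with cutoff functions on the hyperbolic extension of $F$ by $\Gamma$. Cutoff functions built from a visual metric, in combination with the Haagerup inequality, were used by Bunina, Miasnikov and Muliarchyk \cite{BMM} to prove the Atiyah conjecture for torsion--free hyperbolic groups. Here they yield a quadratic inequality for the resolvent, which we solve by the continuity argument familiar from the lace expansion \cite{Sl}.

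The paper is arranged as follows. Section \S2 sets up notation and collects the results we quote. Section \S3 contains the estimate on singular values and the proof of \eqref{eqmain}. Examples are given in Section \S4. In Section \S5 we apply the theorem to the size of classifying spaces.

\section{Preliminaries and Notation}

Suppose that a group acts freely on a set $\cE$ with finitely many orbits. For an equivariant operator $A$ on $\ell^{2}(\cE)$ we write $\Tr A=\sum_{z}\langle\delta_{z},A\delta_{z}\rangle$, with one $z$ from each orbit. Spectral distributions, Fuglede--Kadison determinants and Brown measures are taken with respect to this trace. The Brown measure $\mu_{A}$ satisfies $\Tr\log|1-A|=\int\log|1-\zeta|\,d\mu_{A}(\zeta)$. The following limit theorem is due to Uffe Haagerup and Hanne Schultz \cite{HS}.

\begin{teo}\label{HS}
The distribution of $|A^{l}|^{1/l}$ converges weakly, as $l\to\infty$, to the image of $\mu_{A}$ under $\zeta\mapsto|\zeta|$.
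\end{teo}

Let $h$ be a cellular homotopy equivalence of a finite graph which fixes a vertex and represents $\phi$. Its Jacobian $J(h)$ is the matrix over $\Z F$ by which a lift of $h$ acts on the $1$--chains of the universal cover. Let $\mathsf{t}\in G_{\phi}$ be the corresponding stable letter, so that the chain rule reads $(\mathsf{t}J(h))^{l}=\mathsf{t}^{l}J(h^{l})$. The next formula is Theorem 4.10 of \cite{C1}; see also Section 7.4 of \cite{Lu}.

\begin{teo}
$V(\phi)=\log\det(1-\mathsf{t}J(h))$.
\end{teo}

\begin{cor}\label{lyap}
$V(\phi)=\lim_{l}\frac{1}{l}\Tr\log^{+}|J(h^{l})|$.
\end{cor}

\begin{proof}
We argue as in \cite{Tu} and \cite{De}. Put $A=\mathsf{t}J(h)$. Multiplying $\mathsf{t}$ by a scalar of modulus one defines a trace preserving automorphism, so $\mu_{A}$ is rotation invariant. Hence $\Tr\log|1-A|=\int\log^{+}|\zeta|\,d\mu_{A}(\zeta)$. This number is finite, so $1-A$ has no kernel and the number is $V(\phi)$. Now apply Theorem \ref{HS}, noting that $|A^{l}|=|J(h^{l})|$.
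\end{proof}

Since $L^{2}$--torsion is multiplicative in the index, we also have $V(\phi^{m})=mV(\phi)$.

Let $E$ be a hyperbolic group with a left invariant word metric $d$. We write $(\cdot|\cdot)_{o}$ for the Gromov product at $o$, and $f_{i}$ for the restriction of a function $f$ on $E$ to the sphere of radius $i$. We need the Haagerup inequality of Paul Jolissaint and Pierre de la Harpe in the following form (see \cite{dH}, \cite{OR}, or the proof of Lemma 3.1 in \cite{BMM}).

\begin{teo}\label{RD}
There is $C$ such that $\norm{(f_{i}*f'_{j})_{l}}_{2}\leq C\norm{f_{i}}_{2}\norm{f'_{j}}_{2}$ for all $f,f'$ and all $i,j,l$. Consequently, convolution by $f_{i}$ has norm at most $C(2i+1)\norm{f_{i}}_{2}$.
\end{teo}

By duality, a coefficient $f(\gamma)=\langle\xi,\gamma\xi'\rangle$ of a multiple of the regular representation of $E$ satisfies
\begin{equation}\label{coef}
\norm{f_{i}}_{2}\leq C(2i+1)\norm{\xi}\,\norm{\xi'}.
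\end{equation}
We also use visual metrics (see \cite{GH}, or the proof of Lemma 3.2 in \cite{BMM}). There is $\theta>0$, depending only on $(E,d)$, with the following property. If $\cE$ is a set with a map to $E$ and $o\in E$, then $\cE$ carries a metric $\sigma_{o}$ such that
\begin{equation}\label{visual}
\tfrac{1}{2}e^{-4\theta(u|u')_{o}}\leq\sigma_{o}(u,u')\leq e^{-4\theta(u|u')_{o}}\quad\text{for all } u\neq u'\text{ in }\cE,
\end{equation}
the products being computed in $E$.

Finally, let $\cX$ be Outer space, whose points are marked metric graphs of volume one, with the Lipschitz metric. Balls of the symmetrized metric are compact \cite{FM}, and Hausdorff distances refer to that metric. The projection $\pi:\cX\to\cF$ sends a graph to the set of free factors carried by its proper, connected, noncontractible subgraphs. It is coarsely Lipschitz, $\cF$ is hyperbolic, and $\ell(\phi)>0$ exactly when $\phi$ is fully irreducible \cite{BF}. Spencer Dowdall and Samuel Taylor proved the following (\cite{DT}, Theorems 1.1 and 4.1).

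\begin{teo}\label{DT}
\begin{enumerate}
\item If $\Gamma\leq\Out(F)$ is convex cocompact and purely atoroidal, then its preimage $E_{\Gamma}$ in $\Aut(F)$ is hyperbolic.
\item Let $\gamma:\R\to\cX$ be a $K_{0}$--quasigeodesic such that $\pi\circ\gamma$ is also a $K_{0}$--quasigeodesic. There are $A_{0},\eps_{0},K_{1}>0$, depending only on $K_{0}$, with the following property. Every geodesic line with the same ends as $\gamma$ lies within Hausdorff distance $A_{0}$ of $\gamma$, consists of graphs with no essential loop shorter than $\eps_{0}$, and projects to a parametrized $K_{1}$--quasigeodesic of $\cF$.
\end{enumerate}
\end{teo}

Here two lines have the same ends if their corresponding half--lines are at finite Hausdorff distance.

Folding a train track map gives the following standard object (see \cite{BH} and \cite{HM}).

\begin{teo}\label{axis}
Let $\phi$ be fully irreducible. There are a $\phi$--invariant geodesic line $(\Sigma_{s})_{s\in\R}$ in $\cX$ and marking preserving maps $f_{s's}:\Sigma_{s}\to\Sigma_{s'}$, for $s\leq s'$, with $f_{s''s'}f_{s's}=f_{s''s}$, such that $f_{s's}$ immerses every edge and stretches it uniformly by $e^{s'-s}$. The unmarked graphs and the maps are periodic with period $\log\lambda(\phi)$, and the map over one period represents $\phi$.
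\end{teo}

All vertices of these graphs have valence at least three, so each has at most $n:=3r-3$ edges.

\section{Main Results}

We first isolate the structure needed for the analysis. Fix a hyperbolic group $E$ containing $F$, a number $K\geq n$ and a function $\omega:[0,\infty)\to[0,\infty)$. A \emph{tower} of height $N\geq1$ consists of simplicial trees $T_{0},\dots,T_{N}$ on which $F$ acts freely with at most $n$ orbits of edges, equivariant maps $g_{k}:T_{k}\to T_{k+1}$ taking vertices to vertices, and an equivariant map $\iota:\cE\to E$. Here $\cE_{k}$ is the set of edges of $T_{k}$, which are said to have \emph{level} $k$, and $\cE$ is the disjoint union of the $\cE_{k}$. Distances $d$, geodesics and Gromov products of edges are those of their images under $\iota$. We require three conditions.

\begin{itemize}
\item[(T1)] Every composition $g_{k-1}\cdots g_{j}$ maps each edge onto a possibly trivial edge path without backtracking. Each path $g_{k}(z)$ has at most $K$ edges.
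\item[(T2)] For $k<N$, each $z\in\cE_{k}$ is either \emph{short}, meaning that $g_{k}(z)$ has at most $n$ edges, or \emph{long}, meaning that $g_{k}(z)$ contains at least $n^{2}+2$ edges of every orbit. Some edge of $\cE_{k}$ is long.
\item[(T3)] If $w$ is an edge of $g_{k}(z)$, then $d(z,w)\leq K$. If $z\in\cE_{j}$ and $w\in\cE_{k}$, then $d(z,w)\geq|j-k|/K-K$. Two edges of $T_{k}$ with $d(z,w)\leq D$ are at distance at most $\omega(D)$ in $T_{k}$.
\end{itemize}

Up to and including Theorem \ref{sing}, the constants $c,C>0$ depend only on $F,E,d,K,\omega$ and on any arguments displayed. In particular they do not depend on $N$.

The edges of $g_{k}(z)$ are the \emph{children} of $z$. An edge has at most $K$ children and at most $nK$ parents. A \emph{line of descent} is a sequence of edges, each a child of the previous one. This defines ancestors and descendants, an edge being counted among its own. By (T1), two edges are joined by at most one line of descent. By (T2), every edge has an ancestor in $\cE_{0}$. By (T3), lines of descent are uniform quasigeodesics in $E$. Moreover, $\iota$ is injective on each orbit, and a ball of radius $D$ in $\cE$ meets at most $C(1+D)$ orbits and has at most $C(D)$ elements.

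Two edges $u,u'$ of the same level are \emph{$D$--separated below} if $b\neq b'$ and $(b|b')_{u}\leq D$ whenever $b,b'\in\cE_{N}$ are descendants of $u,u'$ respectively. They are \emph{$D$--separated above} if the same holds for their ancestors in $\cE_{0}$.

\begin{lem}\label{geom}
There is a constant $D_{0}$ with the following properties.
\begin{enumerate}
\item If $a\in\cE_{0}$ is an ancestor of $z$ and $b\in\cE_{N}$ is a descendant of $w$, then every geodesic $[z,w]$ contains a vertex $o$ with $(a|b)_{o}\leq D_{0}$.
\item Let $z,z'\in\cE_{k}$ with $d(z,z')\leq D$, let $m\geq m(D)$, and let $I,I'$ be the sets of descendants of $z,z'$ of level $k+m\leq N$. Then, with at most $C(D)$ exceptions, each pair $(u,u')\in I\times I'$ either has both entries in $I\cap I'$ or is $D_{0}$--separated below. The same holds for ancestors of level $k-m\geq0$ and separation above.
\end{enumerate}
\end{lem}

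\begin{proof}
(1) Let $H$ be the distance between $[z,w]$ and $[a,b]$, and suppose that it is large. By tree approximation, the sides $[z,a]$ and $[w,b]$ travel together, in the same direction, for a length at least $H-C$. By the Morse lemma so do the line going up from $z$ to $a$ and the line going down from $w$ to $b$. Along this stretch the level drops by at least $(H-C)/K$ on the first line and rises by at least as much on the second. Nearby edges have nearby levels, so $H\leq C$. Finally $(a|b)_{o}\leq d(o,[a,b])$.

(2) Let $b,b'\in\cE_{N}$ be descendants of $u,u'$. The edge $u$ is within $C$ of $[z,b]$, hence within $C$ of one of $[z,z']$, $[z',b']$, $[b',b]$. The first is impossible when $m\geq m(D)$. In the second case $u$ is within $C$ of an edge on the line from $z'$ to $b'$. That edge has level within $C$ of $k+m$, so $d(u,u')\leq D_{1}$ for a constant $D_{1}$. Thus, if $d(u,u')>D_{1}$, then $u$ is close to $[b',b]$ and not to $[z',b']$, which gives $b\neq b'$ and $(b|b')_{u}\leq D_{0}$. The argument for ancestors is identical.

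It remains to count the pairs with $d(u,u')\leq D_{1}$ whose entries are not both in $I\cap I'$. We use an elementary fact. If $I,I'$ are the edge sets of two segments in a tree, then at most $C(\Omega)$ pairs in $I\times I'$ are at tree distance at most $\Omega$ without having both entries in $I\cap I'$. Indeed, such a pair lies near an end of the intersection of the segments, or of the bridge between them. For descendants this fact and (T3) give the bound at once.

For ancestors, the pairs $(u,u')$ of level $k-m$ with $d(u,u')\leq D_{1}$ form at most $C$ orbits. Fix one such pair and let $I_{0},I_{0}'$ be the edge sets of its two images in $T_{k}$. If $\gamma\in F$ and $(\gamma u,\gamma u')$ is to be counted, then $(\gamma^{-1}z,\gamma^{-1}z')$ lies in $I_{0}\times I_{0}'$, is at tree distance at most $\omega(D)$, and does not have both entries in $I_{0}\cap I_{0}'$. The action is free, so there are at most $C(D)$ such $\gamma$.
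\end{proof}

For an $F$--invariant kernel $A$ on $\cE\times\cE$ define
$$
\norm{A}_{*}=\max_{z}\sum_{\cO}\sum_{i\geq0}e^{-\theta i}\Big(\sum_{w\in\cO,\ d(z,w)=i}|A(z,w)|^{2}\Big)^{1/2},
$$
where $\cO$ runs over the orbits in $\cE$. Note that $|A(z,w)|\leq e^{\theta d(z,w)}\norm{A}_{*}$. Write $u\sim u'$ if one of these edges is a child of the other, and put
$$
(A\star B)(z,w)=\sum_{u\sim u'}e^{-4\theta(z|w)_{u}}\,|A(z,u)|\,|B(u',w)|.
$$

\begin{lem}\label{alg}
We have $\norm{A\star B}_{*}\leq C\norm{A}_{*}\norm{B}_{*}$. If $A(z,w)=\langle\xi_{z},\xi'_{w}\rangle$ for equivariant families in the unit ball of a multiple of $\ell^{2}(F)$, then $\norm{A}_{*}\leq C$.
\end{lem}

\begin{proof}
Let $A\circ B$ be defined like $A\star B$, but with the sum taken over $u=u'$. Fix $z$ and two orbits $\cO,\cO'$. For $u\in\cO$ and $w\in\cO'$ set
$$
f\big(\iota(z)^{-1}\iota(u)\big)=|A(z,u)|,\qquad f'\big(\iota(u)^{-1}\iota(w)\big)=|B(u,w)|,
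$$
and extend $f,f'$ by zero to $E$. They are well defined by invariance. If $d(z,u)=i$, $d(u,w)=j$ and $d(z,w)=l$, then $2(z|w)_{u}=i+j-l$. By Theorem \ref{RD}, the contribution of $\cO,\cO'$ to the norm of $A\circ B$ at $z$ is at most
$$
\sum_{i,j}\sum_{l\leq i+j}e^{-\theta l-2\theta(i+j-l)}\norm{(f_{i}*f'_{j})_{l}}_{2}
\leq C\sum_{i}e^{-\theta i}\norm{f_{i}}_{2}\sum_{j}e^{-\theta j}\norm{f'_{j}}_{2}.
$$
Summing over $\cO'$ and then over $\cO$ gives $\norm{A\circ B}_{*}\leq C\norm{A}_{*}\norm{B}_{*}$. The indicator $U$ of the relation $\sim$ has $\norm{U}_{*}\leq C$, and $A\star B\leq e^{4\theta K}A\circ(U\circ B)$. This proves the first claim.

For the second, regard $\ell^{2}(F)$ as a subspace of $\ell^{2}(E)$. Then $f$ is the modulus of a two--sided translate of a coefficient of a multiple of the regular representation of $E$. So $\norm{f_{i}}_{2}\leq C(1+i)$ by \eqref{coef}, and only $C(1+i)$ orbits contribute at radius $i$.
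\end{proof}

Orient the edges invariantly. For $j\leq k$ let $J_{kj}:\ell^{2}(\cE_{j})\to\ell^{2}(\cE_{k})$ be the map induced on $1$--chains by $g_{k-1}\cdots g_{j}$, and call $J=J_{N0}$ the \emph{Jacobian} of the tower. The entry of $J_{kj}$ at $(w,z)$ is denoted by $J(w,z)$. It is zero unless $w$ descends from $z$, and then it is the product of the signs along the line of descent. All our matrices are real. For $t>0$ put
$$
R=(t+J^{*}J)^{-1},\qquad Q=t(t+JJ^{*})^{-1},\qquad S=RJ^{*},
$$
so that
\begin{equation}\label{res}
SJ=1-tR,\qquad JS=1-Q,\qquad QJ=tS^{*}.
\end{equation}
For $z\in\cE_{k}$ let $\alpha_{z}=J_{k0}^{*}\delta_{z}$ and $\beta_{z}=J_{Nk}\delta_{z}$. These vectors are supported on the ancestors of $z$ in $\cE_{0}$ and on its descendants in $\cE_{N}$, respectively. Define
$$
X(z,w)=\langle\alpha_{z},R\alpha_{w}\rangle,\qquad Y(z,w)=\langle\beta_{z},Q\beta_{w}\rangle,\qquad P(z,w)=\langle\alpha_{z},S\beta_{w}\rangle.
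$$
The trace property gives, for every level $k$,
\begin{equation}\label{flux}
\sum_{z\in\cE_{k}/F}P(z,z)=\Tr\,(J_{k0}SJ_{Nk})=\Tr\big(J^{*}J(t+J^{*}J)^{-1}\big).
\end{equation}
Our goal is to bound \eqref{flux} from below at some $t$ which is exponentially large in $N$. Set
$$
x_{k}=\max_{z\in\cE_{k}}X(z,z),\qquad y_{k}=\max_{z\in\cE_{k}}Y(z,z),\qquad v=v(t)=\max_{k<N}\sqrt{x_{k}y_{k+1}}.
$$
These numbers are positive by (T2) and continuous in $t$, and $v\to0$ as $t\to\infty$. The triangle inequality gives
\begin{equation}\label{triv}
x_{k+1}\leq(nK)^{2}x_{k},\qquad y_{k}\leq K^{2}y_{k+1},\qquad x_{k}y_{k}\leq(nK)^{2}v^{2}.
\end{equation}
For $z\in\cE_{j}$ and $w\in\cE_{k}$, divide $X(z,w)$, $Y(z,w)$, $P(z,w)$ by $\sqrt{x_{j}x_{k}}$, $\sqrt{y_{j}y_{k}}$, $\sqrt{x_{j}y_{k}}$ respectively, and call the resulting kernels $\hat X,\hat Y,\hat P$. By Lemma \ref{alg}, $\norm{\hat X}_{*}\leq C$ and $\norm{\hat Y}_{*}\leq C$. We say that $t$ is \emph{$\eta$--admissible} if $v(t')\leq\eta$ for all $t'\geq t$.

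\begin{lem}\label{comm}
If $\eta$ is small enough and $t$ is $\eta$--admissible, then the following hold.
\begin{enumerate}
\item $\norm{\hat P}_{*}\leq Cv\leq1$.
\item Let $z,z'\in\cE_{k}$ with $d(z,z')\leq D$. If they are $D$--separated below, then $|Y(z,z')|\leq C(D)\,v\,y_{k}$. If they are $D$--separated above, then $|X(z,z')|\leq C(D)\,v\,x_{k}$.
\end{enumerate}
\end{lem}

\begin{proof}
Let a function $\chi:\cE\to[0,1]$ act by multiplication on each $\ell^{2}(\cE_{k})$, and put $W=\chi J-J\chi$. Telescoping over the levels gives
$$
\langle\xi,W\xi'\rangle=\sum_{(u,u')}\kappa(u,u')\langle\xi,\beta_{u'}\rangle\langle\alpha_{u},\xi'\rangle,\qquad
\kappa(u,u')=J(u',u)\big(\chi(u')-\chi(u)\big),
$$
where $u'$ runs over the children of $u\in\cE$. The sum converges absolutely. By \eqref{res},
\begin{align*}
QWS&=Q\chi-Q\chi Q-tS^{*}\chi S, & SWR&=S\chi S^{*}+tR\chi R-\chi R,\\
SWS&=S\chi-\chi S-S\chi Q+tR\chi S, & RW^{*}Q&=S\chi Q-tR\chi S.
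\end{align*}
Therefore
\begin{gather}
S\chi-\chi S=SWS+RW^{*}Q,\label{idS}\\
Q\chi-\chi Q=QWS-(QWS)^{*},\qquad R\chi-\chi R=SWR-(SWR)^{*}.\label{idQ}
\end{gather}

(1) Fix $z,w\in\cE$ and a geodesic $[z,w]$, and consider the metric $\sigma=\max_{o\in[z,w]}\sigma_{o}$ on $\cE$. By Lemma \ref{geom}(1) and \eqref{visual}, the supports of $\alpha_{z}$ and $\beta_{w}$ are at $\sigma$--distance at least $c$. Let $\chi$ be the minimum of $1$ and $c^{-1}$ times the $\sigma$--distance to the support of $\alpha_{z}$. Then $\chi\alpha_{z}=0$ and $\chi\beta_{w}=\beta_{w}$. If $u\sim u'$ and $o\in[z,w]$, then $(u|u')_{o}\geq d(o,u)-K\geq(z|w)_{u}-K$. Hence
\begin{equation}\label{grad}
|\chi(u')-\chi(u)|\leq Ce^{-4\theta(z|w)_{u}}\qquad\text{for }u\sim u'.
\end{equation}
Evaluating \eqref{idS} between $\alpha_{z}$ and $\beta_{w}$ we obtain
\begin{equation}\label{key}
P(z,w)=\sum_{(u,u')}\kappa(u,u')\Big(P(z,u')P(u,w)+X(z,u)Y(u',w)\Big).
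\end{equation}
After normalization, a term with $u\in\cE_{j}$ acquires the factor $\sqrt{x_{j}y_{j+1}}\leq v$. Thus $|\hat P|\leq Cv(\hat P\star\hat P+\hat X\star\hat Y)$ pointwise. By Lemma \ref{alg}, for every $t>0$,
$$
\norm{\hat P}_{*}\leq C_{1}v\big(1+\norm{\hat P}_{*}^{2}\big).
$$
For a fixed tower, the second part of Lemma \ref{alg} shows that $\norm{\hat P}_{*}$ is finite, is continuous in $t$, and is $O(t^{-1/2})$ as $t\to\infty$. If $v\leq1/(4C_{1})$, it cannot equal $1$. So for $\eta\leq1/(4C_{1})$ it stays below $1$ at all admissible $t$, and then it is at most $2C_{1}v$.

(2) Let $z,z'$ be $D$--separated below. We may assume that $\beta_{z}\neq0$. Using the metric $\sigma_{\iota(z)}$ in the same way, we find $\chi$ with $\chi\beta_{z}=0$, $\chi\beta_{z'}=\beta_{z'}$ and
$$
|\chi(u')-\chi(u)|\leq C(D)e^{-4\theta d(z,u)}\leq C(D)e^{-4\theta(z|z')_{u}}\qquad\text{for }u\sim u'.
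$$
By \eqref{idQ},
$$
Y(z,z')=\sum_{(u,u')}\kappa(u,u')\Big(Y(z,u')P(u,z')-Y(z',u')P(u,z)\Big).
$$
The modulus of this sum is at most $C(D)\,v\,y_{k}\big((\hat Y\star\hat P)(z,z')+(\hat Y\star\hat P)(z',z)\big)$, which is at most $C(D)\,v\,y_{k}$ by (1) and Lemma \ref{alg}. The estimate for $X$ follows likewise from the second identity in \eqref{idQ}, with $\hat P\star\hat X$ in place of $\hat Y\star\hat P$.
\end{proof}

Next we remove the separation hypothesis. This is done together with the proof that $x_{k}$ and $y_{k}$ vary exponentially. Put $L=K+1$.

\begin{lem}\label{growth}
Given $D$ and $\eps>0$, there is $\eta>0$ such that the following hold for all $\eta$--admissible $t$.
\begin{enumerate}
\item $x_{0}\geq1/(2t)$ and $y_{N}\geq1/2$.
\item For $j\leq k$ we have $y_{k}\leq2^{j-k}y_{j}$ and $x_{j}\leq L\,2^{j-k}x_{k}$. Also $X(z,z)\geq x_{k}/L$ for every $z\in\cE_{k}$.
\item Let $z,z'\in\cE_{k}$ with $d(z,z')\leq D$. If they have no common descendant, then $|Y(z,z')|\leq\eps y_{k}$. If they have no common ancestor, then $|X(z,z')|\leq\eps x_{k}$.
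\end{enumerate}
\end{lem}

\begin{proof}
By Lemma \ref{comm}(1) and \eqref{triv}, $|P(z,z)|\leq1/2$ for all $z$ when $\eta$ is small. By \eqref{res}, the number $1-P(z,z)$ equals $tX(z,z)$ on $\cE_{0}$ and $Y(z,z)$ on $\cE_{N}$. This proves (1), and also that $X(z,z)\geq x_{0}/2$ on $\cE_{0}$, since $x_{0}\leq1/t$.

We now prove a conditional form of (3): there is $\eta(D,\eps)$ such that the assertion about $Y$ holds at every level $k$ for which $y_{k+m}\leq L2^{-m}y_{k}$ for all $0\leq m\leq N-k$. Fix $m\geq m(D)$ with $C(D)L2^{-m}\leq\eps/2$, where $C(D)$ comes from Lemma \ref{geom}(2). If $k+m>N$, then $z,z'$ are $Km$--separated below and Lemma \ref{comm}(2) applies directly. Otherwise expand $Y(z,z')=\sum\pm Y(u,u')$ over the descendants $u,u'$ of level $k+m$. The two sets of descendants are disjoint. The exceptional pairs of Lemma \ref{geom}(2) contribute at most $C(D)y_{k+m}\leq\eps y_{k}/2$. The other pairs are separated, so they contribute at most $C(D,m)\,v\,y_{k}$ by Lemma \ref{comm}(2). This is at most $\eps y_{k}/2$ for small $\eta$. In the same way, the assertion about $X$ holds at level $k$ if $x_{k-m}\leq L2^{-m}x_{k}$ for all $0\leq m\leq k$.

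It therefore suffices to prove (2). We do so by induction, using the conditional statement with $D=2K$ and $\eps=1/(Ln^{2}K^{2})$. Distinct children of an edge have no common descendant, and distinct parents have no common ancestor.

Suppose that $y_{j}\geq2y_{j+1}$ for all $j$ with $k<j<N$. Let $e\in\cE_{k}$ be long and expand $Y(e,e)$ over its children. The diagonal terms add up to at least $(n^{2}+2)y_{k+1}$, and the other terms to at most $y_{k+1}$ in modulus. So $y_{k}\geq2y_{k+1}$, and downward induction proves the claim about $y$.

Let $\underline{x}_{k}=\min_{z\in\cE_{k}}X(z,z)$. Suppose that $x_{j}\leq L\underline{x}_{j}$ for $j\leq k$ and that $\underline{x}_{j+1}\geq2\underline{x}_{j}$ for $j<k$. We have seen this for $k=0$. Let $s\geq\underline{x}_{k}$ be the sum of $X(z,z)$ over the orbits of long edges of level $k$. An edge $e\in\cE_{k+1}$ has between $n^{2}+2$ and $K$ parents in each long orbit, and at most $n^{2}$ short parents. Expand $X(e,e)$ over its parents. The off--diagonal terms add up to at most $x_{k}/L\leq s$ in modulus. Hence
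$$
(n^{2}+1)s\leq X(e,e)\leq(K+1+n^{2}L)s=L(n^{2}+1)s.
$$
Thus $\underline{x}_{k+1}\geq2\underline{x}_{k}$ and $x_{k+1}\leq L\underline{x}_{k+1}$, which completes the induction.
\end{proof}

The following Lemma ties $v$ to the trace \eqref{flux}.

\begin{lem}\label{product}
Given $\eps>0$, there is $\eta>0$ such that for all $\eta$--admissible $t$ and all $e\in\cE$,
$$
|P(e,e)-X(e,e)Y(e,e)|\leq\eps v^{2}.
$$
\end{lem}

\begin{proof}
Let $e\in\cE_{k}$ and take $z=w=e$ in \eqref{key}. By \eqref{grad}, $|\kappa(u,u')|\leq Ce^{-4\theta d(e,u)}$. By \eqref{triv} and Lemmas \ref{alg} and \ref{comm}, the terms quadratic in $P$ add up to $O(v^{4})$. The functions $\hat X(e,\cdot)$ and $\hat Y(e,\cdot)$ have $\ell^{2}$--norm at most $Ce^{\theta i}$ on the sphere of radius $i$ about $e$. By the Cauchy--Schwarz inequality, for every $D$,
\begin{equation}\label{local}
P(e,e)=\sum_{d(e,u)\leq D}\kappa(u,u')X(e,u)Y(u',e)+O\big(v^{4}+e^{-2\theta D}v^{2}\big).
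\end{equation}

Let $B$ be the ball of radius $D+K$ about $e$. For a large integer $m$ put $k_{-}=\max(k-m,0)$ and $k_{+}=\min(k+m,N)$. The levels of the edges of $B$ lie between $k_{-}$ and $k_{+}$. Define
\begin{align*}
X'(z,z')&=\sum_{a\in\cE_{k_{-}}}J(z,a)J(z',a)X(a,a),\\
Y'(z,z')&=\sum_{b\in\cE_{k_{+}}}J(b,z)J(b,z')Y(b,b).
\end{align*}
We claim that, given $D$ and $\eps'>0$, we can choose $m$ and then $\eta$ so that
\begin{equation}\label{diag}
|X-X'|\leq\eps'x_{k}\quad\text{and}\quad|Y-Y'|\leq\eps'y_{k}\quad\text{on }B\times B.
\end{equation}
Both $Y$ and $Y'$ are unchanged when an argument of level less than $k_{+}$ is replaced by the signed sum of its children. At the cost of enlarging $D$ and shrinking $\eps'$, we may thus assume that $z$ and $z'$ have the same level. Then $Y(z,z')-Y'(z,z')$ is a signed sum of at most $C(D,m)$ terms $Y(b,b')$. Here $b\neq b'$ are descendants of $z,z'$ of level $k_{+}$, and $d(b,b')\leq C(D,m)$. If $k_{+}=N$, Lemma \ref{growth}(3) applies to every term. If $k_{+}<N$, the exceptional pairs of Lemma \ref{geom}(2) contribute at most $C(D)2^{-m}y_{k}$, and we fix $m$ so that this is at most $\eps'y_{k}/2$. Every other pair is either separated below, or consists of two descendants of $z$ and so has no common descendant. By Lemmas \ref{comm}(2) and \ref{growth}(3), these pairs contribute at most $\eps'y_{k}/2$ when $\eta$ is small. The proof for $X$ is the same, and \eqref{diag} follows.

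By \eqref{triv} and Lemma \ref{growth}(2), $|X|\leq C(D)x_{k}$ and $|Y|\leq C(D)y_{k}$ on $B\times B$. So, for $\eps'\leq1$, replacing $X,Y$ by $X',Y'$ changes the sum in \eqref{local} by at most $C(D)\eps'v^{2}$. The new sum is $\sum_{a,b}X(a,a)Y(b,b)\,\tau(a,b)$, where
$$
\tau(a,b)=\sum_{d(e,u)\leq D}\big[J(b,e)J(e,a)\big]\big[J(b,u')J(u',u)J(u,a)\big]\big(\chi(u')-\chi(u)\big).
$$
There is at most one line of descent from $a$ to $b$. Hence the product of the two square brackets is $1$ if this line exists, passes through $e$ and has $(u,u')$ as one of its steps. Otherwise the product is $0$.

Suppose that the line exists and passes through $e$, and that $Y(b,b)\neq0$. Then it extends to a line from level $0$ to level $N$, along which $\chi$ goes from $0$ to $1$. By \eqref{grad} and (T3), the steps with $d(e,u)>D$ account for $O(e^{-2\theta D})$ of this increase. So $\tau(a,b)=1+O(e^{-2\theta D})$, and the new sum equals $(1+O(e^{-2\theta D}))X'(e,e)Y'(e,e)$. Using \eqref{diag} once more,
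$$
|P(e,e)-X(e,e)Y(e,e)|\leq\big(Ce^{-2\theta D}+C(D)\eps'+Cv^{2}\big)v^{2}.
$$
It remains to choose $D$, $\eps'$, $m$ and $\eta$, in this order.
\end{proof}

\begin{teo}\label{sing}
There is $c>0$ such that the Jacobian $J$ of every tower of height $N$ satisfies
$$
\Tr\,\mathbf{1}_{[c\,2^{N},\infty)}(J^{*}J)\geq c.
$$
\end{teo}

\begin{proof}
Fix $\eta\leq1$ for which parts (1) and (2) of Lemma \ref{growth} hold and Lemma \ref{product} holds with $\eps=1/(2nL)$. Every $\eta$--admissible $t$ satisfies $1\geq x_{0}y_{1}\geq2^{N-3}/t$. So the admissible values form a half--line $[t_{0},\infty)$ with $t_{0}\geq2^{N-3}$, and $v(t_{0})=\eta$ by continuity.

Take $t=t_{0}$. Choose $k$ with $x_{k}y_{k+1}=\eta^{2}$, and $e\in\cE_{k}$ with $Y(e,e)=y_{k}$. By Lemma \ref{growth}(2), $X(e,e)Y(e,e)\geq\eta^{2}/L$. The corresponding products for the other orbits are nonnegative. By \eqref{flux} and Lemma \ref{product},
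$$
\Tr\big(J^{*}J(t_{0}+J^{*}J)^{-1}\big)\geq\frac{\eta^{2}}{L}-n\eps\eta^{2}=\frac{\eta^{2}}{2L}=:p.
$$
The spectrum of $J^{*}J$ below $pt_{0}/(2n)$ contributes at most $p/2$ to this trace. Hence the rest of the spectrum has mass at least $p/2$.
\end{proof}

From here on $\Gamma$ is convex cocompact and purely atoroidal, $E=E_{\Gamma}$, and $F$ is identified with the group of inner automorphisms. Constants depend only on $\Gamma$.

\begin{lem}\label{tower}
There are $K,\omega,c,C$ with the following property. For every $\phi\in\Gamma$ of infinite order, some power $\phi^{m}$, $m\geq1$, is represented by a cellular map $h$ fixing a vertex such that, for every $l\geq1$, there is a tower of height $N\geq c\,lm\log\lambda(\phi)$ whose Jacobian satisfies $J^{*}J\leq C|J(h^{l})|^{2}$.
\end{lem}

\begin{proof}
The group $\Gamma$ is hyperbolic and $\phi$ is fully irreducible. Fix a base point of $\cX$, independently of $\phi$. The orbit of a geodesic of $\Gamma$ joining the two fixed points of $\phi$ is a uniform quasigeodesic both in $\cX$ and in $\cF$. Suitably oriented, it has the same ends as the line $(\Sigma_{s})$ of Theorem \ref{axis}. So the conclusions of Theorem \ref{DT}(2) hold for this line, with constants independent of $\phi$. We may assume that $\eps_{0}\leq1/n$.

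Fix $\Lambda$ with $e^{\Lambda}\geq2+2/\eps_{0}$. Choose integers $m,q\geq1$ so that $\Lambda'=m\log\lambda(\phi)/q$ lies in $[\Lambda,2\Lambda]$. Let $T_{k}$ be the universal cover of $\Sigma_{k\Lambda'}$, and let $f_{k}:T_{k}\to T_{k+1}$ be the equivariant lift of the map in Theorem \ref{axis}.

\smallskip
\noindent\emph{Condition} (T1). Orient the edges of the graphs, periodically in $k$ with period $q$. For a vertex $x$ of $T_{k}$ let $g_{k}(x)=f_{k}(x)$ if this point is a vertex. Otherwise let $g_{k}(x)$ be the initial vertex of the edge containing $f_{k}(x)$. Extend $g_{k}$ by sending edges to geodesics. The composition $g_{q-1}\cdots g_{0}$ covers a cellular map $h$ representing $\phi^{m}$, and $g_{lq-1}\cdots g_{0}$ covers $h^{l}$. After multiplying $m$ and $q$ by the same integer, $h$ fixes a vertex.

Call a path in $T_{k}$ \emph{legal} if all the maps $f_{j}\cdots f_{k}$ are injective on it. Edges are legal, and legality is a local condition. If $\pi_{0}$ is a nontrivial legal edge path, then the smallest edge path containing $f_{k}(\pi_{0})$ is therefore legal. Moving points to initial vertices is weakly monotone along this path. So $g_{k}$ maps $\pi_{0}$ onto a legal edge path without backtracking, and the first part of (T1) follows by induction.

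If $\pi_{0}$ has metric length $s$, then the length of $g_{k}(\pi_{0})$ is within $2$ of $e^{\Lambda'}s$. A reduced path with more than $n$ edges has length at least $\eps_{0}$, because its projection contains an essential loop. This bounds the number of edges of $g_{k}(z)$ uniformly. It also follows that legal edge paths of length at least $\eps_{0}$ at least double in length at each step.

\smallskip
\noindent\emph{Condition} (T3). Each $\Sigma_{k\Lambda'}$ lies in the translate, by some $\gamma_{k}\in\Gamma$, of a fixed compact subset of $\cX$. This subset meets finitely many simplices. Lift $\gamma_{k}$ to $\tilde\gamma_{k}\in E$. Then $T_{k}$ is one of finitely many model $F$--trees, with the action precomposed by $\tilde\gamma_{k}^{-1}$. For each model fix an equivariant map $\iota_{0}$ from its edges to $F$, and put $\iota(z)=\tilde\gamma_{k}\iota_{0}(z)$ for $z\in\cE_{k}$. This map is equivariant. As there are finitely many models, a bound on $d$ within one level is equivalent to a bound on tree distance, uniformly in $k$.

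The projection $E\to\Gamma$ and the orbit map $\Gamma\to\cX$ are Lipschitz, and $(\Sigma_{s})$ is a geodesic. So $d(z,w)\geq c|j-k|-C$ for $z\in\cE_{j}$ and $w\in\cE_{k}$. Now let $w$ be a child of $z$, and let $x$ be a basis element of $F$. The element $\iota(z)x\iota(z)^{-1}$ of $F$ moves $z$ a bounded distance in $T_{k}$, hence moves $w$ a bounded distance in $T_{k+1}$. Thus the automorphism $\iota(w)^{-1}\iota(z)$ sends every basis element into a fixed finite subset of $F$. There are finitely many such automorphisms, so $d(z,w)\leq C$.

\smallskip
\noindent\emph{Condition} (T2). This will hold after discarding some levels. Let $\pi_{0}$ be a legal path in $T_{k}$ with more than $n$ edges, and let $A_{j}\subset T_{j}/F$ be the connected subgraph crossed by its image at level $j\geq k$. The graph $A_{k}$ is not contractible, and its fundamental group is conjugate into that of $A_{j}$. If $A_{j}$ is a proper subgraph, then both groups are proper free factors, so $T_{k}/F$ and $T_{j}/F$ project at bounded distance in $\cF$. By Theorem \ref{DT}(2), this bounds $j-k$. Thus after a bounded number of steps the image of $\pi_{0}$ meets every orbit of edges. Lengths double, so after a bounded number of steps the image contains $n^{2}+2$ edge--disjoint subpaths with $n+1$ edges each, and the same reasoning applies to each of them. Hence there is a constant $m_{0}$ such that, at all levels $j\geq k+m_{0}$, the image of $\pi_{0}$ contains at least $n^{2}+2$ edges of every orbit.

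Fix $k$ and an orbit of edges of $T_{k}$. With respect to the composition from level $k$ to level $j>k$, this orbit is short until its image first has more than $n$ edges, and it is long from $m_{0}$ levels later onwards. The longest edge has length at least $1/n\geq\eps_{0}$, so it becomes long after a bounded number of steps. We conclude that there is $j>k$, with $j-k$ bounded, for which every edge is short or long and some edge is long.

Starting from $k_{0}=0$, we obtain levels $k_{0}<k_{1}<\cdots$ with bounded gaps. The trees $T_{k_{i}}$ and the composed maps satisfy (T1)--(T3) with uniform $K$ and $\omega$. Let $N$ be the least index with $k_{N}\geq lq$. Then $N\geq c\,lq$. The Jacobian of the tower $T_{k_{0}},\dots,T_{k_{N}}$ is the chain map $J(h^{l})$ followed by boundedly many chain maps, each of bounded norm.
\end{proof}

We can now state and prove the volume theorem.

\begin{teo}\label{main}
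Let $\Gamma\leq\Out(F)$ be convex cocompact and purely atoroidal. There is $c>0$ such that, for every $\phi\in\Gamma$,
$$
c\log\lambda(\phi)\leq V(\phi)\leq\frac{r}{2}\log\lambda(\phi)
\qquad\text{and}\qquad
c\,\ell(\phi)\leq V(\phi)\leq c^{-1}\ell(\phi).
$$
\end{teo}

\begin{proof}
All the terms vanish if $\phi$ has finite order. Otherwise take $m$ and $h$ from Lemma \ref{tower}. The group $E_{\Gamma}$ is hyperbolic by Theorem \ref{DT}(1), so Theorem \ref{sing} applies. It shows that $|J(h^{l})|^{2}$ has spectral mass at least $c$ in $[c\,2^{N},\infty)$, where $N\geq c\,lm\log\lambda(\phi)$. Hence
$$
\Tr\log^{+}|J(h^{l})|\geq c\,lm\log\lambda(\phi)-C.
$$
By Corollary \ref{lyap}, $mV(\phi)=V(\phi^{m})\geq c\,m\log\lambda(\phi)$.

For the upper bound, let $h$ instead be a map of the rose representing $\phi$. Then $\Tr|J(h^{l})|^{2}$ is the total reduced length of the images of the $r$ petals, and its exponential growth rate is $\lambda(\phi)$. By concavity,
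$$
\Tr\log^{+}|J(h^{l})|\leq\frac{r}{2}\log\big(1+\Tr|J(h^{l})|^{2}\big),
$$
so $V(\phi)\leq\frac{r}{2}\log\lambda(\phi)$.

Finally, the maps $\Gamma\to\cX\to\cF$ are coarsely Lipschitz and their composition is a quasi--isometric embedding. So the stable word length of $\phi$ in $\Gamma$, the period $\log\lambda(\phi)$ of its axis in $\cX$, and $\ell(\phi)$ are comparable, uniformly in $\phi$.
\end{proof}

\begin{obs}
A hyperbolic group has finitely many conjugacy classes of bounded stable length. Hence, for each $V_{0}$, only finitely many conjugacy classes of $\Gamma$ satisfy $V(\phi)\leq V_{0}$. The number $V(\phi)$ depends only on the abstract group $G_{\phi}$. So each isomorphism class of groups arises from finitely many conjugacy classes of $\Gamma$, and $G_{\phi}\cong G_{\psi}$ forces $\ell(\phi)\leq C\ell(\psi)$ for $\phi,\psi\in\Gamma$.
\end{obs}

\section{Examples}

We illustrate the scope of Theorem \ref{main} with four examples.

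\begin{ej}(Cyclic groups)
Let $\phi$ be fully irreducible and atoroidal. Then $\langle\phi\rangle$ is convex cocompact by \cite{BF}. Since $V$ is homogeneous, the theorem reduces in this case to the inequality $V(\phi)>0$ predicted in \cite{C1}.
\end{ej}

\begin{ej}(Schottky groups)
Let $\phi$ and $\psi$ be atoroidal and fully irreducible, with no common nontrivial power. For large $m$, the elements $\phi^{m}$ and $\psi^{m}$ freely generate a convex cocompact, purely atoroidal group (see Section 9 of \cite{DT}). Therefore
$$
c\,|w|\leq V\big(w(\phi^{m},\psi^{m})\big)\leq C\,|w|
$$
for every cyclically reduced word $w$ in two letters, with constants independent of $w$.
\end{ej}

\begin{ej}(Random walks)
Consider finitely many independent simple random walks on $\Out(F)$. By \cite{TT}, their positions at time $l$ generate a convex cocompact, purely atoroidal group with probability tending to one. So Theorem \ref{main} applies to a random subgroup. In another direction, fix a non--elementary $\Gamma$ as in the theorem and let $\phi_{l}$ be a simple random wal on $\Gamma$. Its translation length grows linearly \cite{MT}. Hence $c\,l\leq V(\phi_{l})\leq C\,l$ with probability tending to one.
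\end{ej}

\begin{ej}(Dehn twists)
Some hypothesis on $\Gamma$ is needed for the comparison with the stretch factor. Composing a pseudo--Anosov map with high powers of a suitable Dehn twist produces mapping tori of bounded volume whose stretch factors tend to infinity (see \cite{LM} and \cite{KKT}). On a punctured surface this gives a sequence in $\Out(F)$ with $V/\log\lambda\to0$.
\end{ej}

\section{Complexity of free--by--cyclic groups}

Let $\Delta(G_{\phi})$ be the least number of triangles in a finite aspherical simplicial $2$--complex with fundamental group $G_{\phi}$. For closed fibered hyperbolic $3$--manifolds, Lackenby and Purcell \cite{LP} showed that the least number of tetrahedra in a triangulation is comparable to the translation length of the monodromy in the mapping class group. Theorem \ref{main} gives a counterpart for free--by--cyclic groups.

\begin{teo}
Let $\Gamma\leq\Out(F)$ be convex cocompact and purely atoroidal. There is $C$ such that, for every $\phi\in\Gamma$ of infinite order,
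$$
C^{-1}\ell(\phi)\leq\Delta(G_{\phi})\leq C\,\ell(\phi).
$$
\end{teo}

\begin{proof}
Take a complex with $\Delta=\Delta(G_{\phi})$ triangles, and let $\partial_{1},\partial_{2}$ be the boundary maps of its universal cover. The group $G_{\phi}$ is residually finite. So integer matrices over it have determinant at least one, and its $L^{2}$--torsion can be computed from any finite classifying space (see Chapter 13 of \cite{Lu}). The complex is $L^{2}$--acyclic, being homotopy equivalent to a mapping torus, so $\partial_{2}$ is injective. Since $\Tr\,\partial_{2}^{*}\partial_{2}=3\Delta$, concavity gives
$$
V(\phi)=\log\det\partial_{2}-\log\det\partial_{1}\leq\frac{\Delta}{2}\log3.
$$
The lower bound now follows from Theorem \ref{main}.

Conversely, in the hyperbolic group $\Gamma$ the element $\phi$ is conjugate to a product of at most $C\ell(\phi)$ generators. Represent each generator by a fixed map of the rose, and glue the mapping cylinders cyclically. The result is an aspherical $2$--complex with fundamental group $G_{\phi}$. It has a triangulation with a bounded number of triangles in each cylinder.
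\end{proof}

\end{document}
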